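\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\def\CL{\mathcal{L}}
\def\CR{\mathcal{R}}
\def\Int{\operatorname{int}}
\def\id{\operatorname{id}}
\def\tr{\operatorname{tr}}
\numberwithin{equation}{section}

\title{Analytic maps with prescribed periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the converse of the Shub--Sullivan theorem, in the real-analytic
category, for closed simply connected manifolds of dimension at least six:
a self-map is homotopic to an analytic map with finitely many periodic
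points if and only if the Lefschetz numbers of its iterates are bounded.
The periodic points can all be removed if and only if these numbers vanish.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A theorem of Shub and Sullivan \cite{SS1} says that a $C^1$ self-map $f$ of a
closed manifold has infinitely many periodic points whenever its Lefschetz
numbers $L(f^n)$ are unbounded. Together with the Lefschetz fixed point theorem,
it gives two homotopy invariant obstructions, one to having finitely many
periodic points and one to having none. The converse problem asks whether there
are any others on a simply connected manifold.

This problem has been studied extensively for a bounded range of periods
\cite{BGW, GJ, GK, J, MP}. Jezierski \cite{J} removes the points of period
dividing a given number, Graff and Jezierski \cite{GJ} find the least number of
such points for $C^1$ maps, and Graff and Kaczkowska \cite{GK} study this number
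when $L(f^n)$ is periodic. In these works the deformed map depends on the given
number, and longer orbits are not controlled. The criteria of \cite{FS, SS2} for
isotopy to a Morse--Smale diffeomorphism do control all periods. However, they
require every eigenvalue on homology to be a root of unity, and they involve a
further obstruction coming from ideal class groups.

Here we shall solve the converse problem in dimensions at least six, for all
periods at once and by real-analytic maps. We show that any finite list of
hyperbolic orbits which is compatible with the Lefschetz zeta function of $f$ is
the complete list of periodic orbits of an analytic map homotopic to $f$
(Theorem \ref{main}). In particular, the two obstructions above are the only
ones. The eigenvalues on homology need not be roots of unity, so the maps we
obtain often have positive entropy.

Analyticity does not follow from a smooth construction by ordinary
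approximation, because the absence of periodic points is not an open condition.
We therefore place the whole chain recurrent set inside closed invariant
submanifolds of dimension at most three. Apart from the prescribed orbits, these
carry irrational rotations or skew products over them, and this structure can be
kept under analytic approximation. We use Asimov's round handles \cite{As}. The
fitting of a map to a handle decomposition follows Shub and Sullivan \cite{SS2},
and the use of Grothendieck groups of endomorphisms follows Franks and Shub
\cite{FS}. We do not treat dimensions below six or nontrivial fundamental groups,
and our maps are in general not invertible.

Section 2 recalls zeta functions, and Section 3 introduces elementary pairs.
In Section 4 we filter the manifold by such pairs, and in Section 5 we build a
map along the filtration. The realization theorem is proved in Section 6. The
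analytic approximation is carried out in Appendix A.

Throughout, $M$ is a closed, simply connected, real-analytic manifold of
dimension $m\ge 6$. We put $S^1=\R/\Z$ and $I=[-1,1]$, and we fix an irrational
number $\alpha$. Corners are smoothed without mention.

\section{Lefschetz zeta functions}
\subsection{Periodic orbits}
The {\it Lefschetz zeta function} of a continuous map $f:M\to M$ is
\[
\zeta_f(t)=\exp\sum_{n\ge1}\frac{L(f^n)}{n}t^n
=\prod_i\det\bigl(1-tf_*|H_i(M;\Q)\bigr)^{(-1)^{i+1}} .
\]
\begin{thm}[\cite{SS1}]\label{shub}
If a $C^1$ map $g:M\to M$ has finitely many periodic points, then the sequence
$L(g^n)$ is bounded.
\end{thm}
\begin{lem}[\cite{BB, BGW}]\label{bounded}
The sequence $L(f^n)$ is bounded if and only if
$\zeta_f(t)=\prod_{p\ge1}(1-t^p)^{-a_p}$ for integers $a_p$, all but finitely
many of which are zero.
\end{lem}

An orbit of least period $p$ of a $C^1$ map $g$ is {\it hyperbolic} if $dg^p$ has
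no eigenvalue of modulus one along it. Its {\it type} is the triple
$(p,\epsilon,\Delta)$, where $\epsilon=(-1)^u$, $u$ is the dimension of the
expanding subspace, and $\Delta$ is the sign of the determinant of $dg^p$ on that
subspace. Each point of the orbit has index $\epsilon\Delta^j$ for $g^{jp}$.
Suppose that $g$ is homotopic to $f$ and that its periodic points form finitely
many hyperbolic orbits, of types $(p_i,\epsilon_i,\Delta_i)$. Then the Lefschetz
formula gives the well-known identity (see \cite{F})
\begin{equation}\label{zeta}
\zeta_f(t)=\prod_i(1-\Delta_it^{p_i})^{-\epsilon_i}.
\end{equation}

\subsection{Integer matrices}
We identify a square integer matrix with a free $\Z$-module equipped with an
endomorphism. These objects form an exact category. By Almkvist's theorem
\cite{Al}, the class of an object in its Grothendieck group $K_0$ is determined
by the characteristic polynomial.
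\begin{lem}\label{matrix}
Let $E$ and $O$ be integer matrices with the same characteristic polynomial.
There are integer matrices $V$, $X_1$, $X_2$ such that each of $E\oplus V$ and
$O\oplus V$ is conjugate over $\Z$ to a matrix of the form
$\left(\begin{smallmatrix}X_1&*\\0&X_2\end{smallmatrix}\right)$.
\end{lem}
\begin{proof}
We use Heller's criterion \cite{H}. Write $E\sim O$ if there are exact sequences
$0\to U\to V_i\to W\to0$, $i=1,2$, with $E\oplus V_1\cong O\oplus V_2$. This is an
equivalence relation. It is compatible with direct sums, it allows cancellation
of summands, and it identifies any extension with the split one. Hence equality
in $K_0$ implies $E\sim O$. Now take $V=V_1$, $X_1=O\oplus U$ and $X_2=W$.
\end{proof}

\section{Round handles}
\subsection{Elementary pairs}
Let $N\subset N'$ be compact, simply connected $m$-manifolds. A {\it round
$k$-handle} is a copy of $S^1\times D^k\times D^l$, $k+l=m-1$, attached to
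$\partial N$ along $S^1\times\partial D^k\times D^l$. Its {\it core} is
$S^1\times D^k\times0$, and its {\it base circle} is $S^1\times\{*\}\times0$ for a
point $*\in\partial D^k$. A {\it cap} is a null-homotopy of the base circle in $N$.

Let $\CL$ denote the free loop space, and assume $k\ge2$. A core together with a
cap defines a class
\[
c\in\pi_k(\CL N',\CL N),
\]
based at a constant loop. The constant loops form a simply connected subspace of
$\CL N$, so the choice of this base point is immaterial. A self-map of the pair
$(N',N)$ therefore acts on this group, and the action depends only on its
homotopy class. For $k\ge3$, the constant loops split the evaluation fibration and
give a natural isomorphism
\begin{equation}\label{split}
\pi_k(\CL N',\CL N)\cong\pi_k(N',N)\oplus\pi_{k+1}(N',N).
\end{equation}

\begin{defn}\label{elementary}
Let $f$ be a self-map of $(N',N)$. The pair is {\it elementary} for $f$ in either
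of the following cases.
\begin{enumerate}
\item[(H)] $N'$ is $N$ with ordinary $k$-handles attached, $k\in\{2,3\}$, and $f$
acts on $H_k(N',N)$, in the basis of cores, by $P\oplus0$ for a signed
permutation matrix $P$.
\item[(R)] $N'$ is $N$ with $r$ disjoint round $k$-handles attached, $k\ge2$, and
there are caps such that $f$ maps the subgroup generated by the classes
$c_1,\dots,c_r$ into itself. If $r>1$, we also require that $l\ge2$, that
$\partial N$ is connected, and that the caps lie in $\partial N$.
\end{enumerate}
\end{defn}
\begin{lem}\label{zero}
In case {\rm (R)}, all iterates of $f$ have Lefschetz number zero on $H_*(N',N)$.
\end{lem}
\begin{proof}
Consider the natural homomorphisms from $\pi_k(\CL N',\CL N)$ to $H_k(N',N)$ and
to $H_{k+1}(N',N)$. Each sends $c_1,\dots,c_r$ to a basis. So $f$ acts by the same
matrix on these two groups, and the other homology groups vanish.
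\end{proof}

\subsection{Two constructions}
For $q\ge2$, a {\it $q$-handlebody} will mean a union of one $0$-handle and of
handles with indices in $\{2,\dots,q\}$. We use the fact that a map of CW pairs
which is a homotopy equivalence on both spaces is a homotopy equivalence of pairs.
\begin{lem}\label{down}
Let $Q$ be a $q$-handlebody. Assume either that $4\le q\le m-2$, or that $q=m$ and
there is just one $m$-handle. Then $Q$ contains a $(q-1)$-handlebody $N$ such that
any map $f:Q\to Q$ is homotopic to one for which $(Q,N)$ is elementary of type
{\rm (R)}. The handles of $N$ are those of $Q$ of index less than $q$, together
with some $(q-2)$-handles.
\end{lem}
\begin{proof}
Let $Q_-$ be the union of the handles of index less than $q$. By cellular
approximation we may assume $f(Q_-)\subset Q_-$. The cores $b_1,\dots,b_r$ of the
$q$-handles form a basis of $\pi_q(Q,Q_-)\cong H_q(Q,Q_-)$. Let $A$ be the matrix
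of $f$ in this basis.

Write each $q$-handle as $D^{q-2}\times D^2\times D^l$ with $l=m-q$, and add the
$(q-2)$-handle $D^{q-2}\times\frac12D^2\times D^l$ to $Q_-$. Call the result $N$.
What remains of each $q$-handle is a round $(q-1)$-handle. Take its base circle to
be $\{x\}\times\partial(\frac12D^2)\times0$, with cap
$\{x\}\times\frac12D^2\times0$. If $q\le m-2$, then $l\ge2$, the boundary
$\partial N$ is connected, and the cap can be pushed into the sphere
$\{x\}\times\partial(\frac12D^2\times D^l)\subset\partial N$.

Let $a_i\in\pi_{q-1}(Q,N)$ be the class of the slice $\theta=0$ of the $i$th round
core. We claim that $c_i=(a_i,\pm b_i)$ under \eqref{split}. It suffices to check
this in the pair $(D^q,S^{q-1}\cup D^{q-2})$. The boundary of the second component
lies in
\[
\pi_{q-1}(S^{q-1}\vee S^{q-2})=\pi_{q-1}(S^{q-1})\oplus\pi_{q-1}(S^{q-2}),
\]
where the equality uses $q\ge4$. After $S^{q-1}$ is collapsed, the attaching maps
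of the slices are independent of $\theta$. So the part in $\pi_{q-1}(S^{q-2})$ is
zero. The other part is a generator, by homology. This proves the claim, and we
orient the circles so that the sign is $+$.

The discs $a_i$ define a homotopy equivalence of pairs
\[
\Bigl(Q\vee\bigvee_iD^{q-1},\ Q_-\vee\bigvee_iS^{q-2}\Bigr)\longrightarrow(Q,N).
\]
On the left, take the wedge of $f$ with the cone on a self-map of
$\bigvee_iS^{q-2}$ with matrix $A$. Transported to $(Q,N)$, this map is homotopic
to $f$ on $Q$. It acts by $A$ on the $a_i$ and on the $b_i$, and hence on the $c_i$.
\end{proof}

The second construction is Asimov's fundamental lemma, with the class $c$ recorded.
\begin{lem}\label{asimov}
Suppose that $\partial N$ is connected and that $N'$ is obtained from $N$ by
attaching $r$ three-handles and $r$ four-handles, all disjoint. Let $a_i$ and $b_i$
be the classes of their cores. Then $N'$ is obtained from $N$ by attaching $r$
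round $3$-handles, with caps in $\partial N$, such that $c_i=(a_i,b_i)$.
\end{lem}
\begin{proof}
We recall the construction of \cite{As}. The attaching spheres have codimension at
least two in $\partial N$, so we can join $S^2_i$ to $S^3_i$ by disjoint arcs. Take
a thin product $S^1\times S^2_i$ in the framed normal bundle of $S^2_i$, and form
its connected sum with $S^3_i$ along the arc. Attach a round handle there. Cutting
this handle along $\theta=0$ gives the $i$th $3$-handle, followed by a $4$-handle
attached along the connected sum of $S^3_i$ with a trivial sphere. The framing can
be chosen freely on the summand $S^3_i$, so this is the $i$th $4$-handle up to
isotopy.

As a cap, use the normal $2$-disc bounded by the base circle. Up to homotopy, the
attaching map $S^1\times S^2\to S^2_i\vee S^3_i$ pinches off a ball onto $S^3_i$
and is the projection to $S^2_i$ on the rest. Hence $c_i=(a_i,b_i)$ for suitable
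orientations.
\end{proof}

\section{Elementary filtrations}
Let $f:M\to M$ be continuous, and fix a finite list of triples
$(p_i,\epsilon_i,\Delta_i)$, with $p_i\ge1$ and $\epsilon_i,\Delta_i=\pm1$, which
satisfies \eqref{zeta}. Let $P_+$ be the signed permutation matrix which has, for
each $i$ with $\epsilon_i=1$, one cycle of length $p_i$ whose signs have product
$\Delta_i$. Define $P_-$ in the same way for $\epsilon_i=-1$. Then
\begin{equation}\label{zetaP}
\zeta_f(t)=\det(1-tP_-)/\det(1-tP_+).
\end{equation}
\begin{prop}\label{filtration}
After a homotopy, $f$ preserves a filtration
\[
S^3\times D^{m-3}=M_0\subset M_1\subset\dots\subset M_s=M
\]
such that $f|M_0$ is homotopic to the identity in $M_0$ and every pair
$(M_{j+1},M_j)$ is elementary. Two pairs are of type {\rm (H)}: one with $k=2$ and
$P=P_+$, and one with $k=3$ and $P=P_-$. The others are of type {\rm (R)}.
\end{prop}
\begin{proof}
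We construct the filtration from the top. A homotopy of $f$ inside one member
extends to a homotopy which preserves all the larger members, so pairs already
constructed remain elementary. Empty sets of handles are allowed.

{\it Step 1: reduction to a $3$-handlebody.}
By \cite{Mi}, $M$ has a handle decomposition with one $0$-handle, one $m$-handle,
and no handles of index $1$ or $m-1$. Apply Lemma \ref{down} for $q=m$, and then
for $q=m-2,\dots,4$. We reach a $3$-handlebody $Q$ preserved by $f$.

Let $Q_2$ be the union of its $0$- and $2$-handles. We may assume
$f(Q_2)\subset Q_2$. Let $A_2$ and $A_3$ be the matrices of $f$ on $H_2(Q_2)$ and
$H_3(Q,Q_2)$. By Lemma \ref{zero},
\[
\zeta_f(t)=\frac{\det(1-tA_3)}{(1-t)\det(1-tA_2)}.
\]
Add zero blocks to $P_\pm$, keeping the notation, so that
\[
E=(1)\oplus A_2\oplus P_-\qquad\text{and}\qquad O=A_3\oplus P_+
\]
have the same size. By \eqref{zetaP} they have the same characteristic polynomial.
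Choose $V$, $X_1$, $X_2$ as in Lemma \ref{matrix}, and put $X_0=(1)$.

{\it Step 2: stabilization.}
Create cancelling pairs of $2$- and $3$-handles in $Q$, as many as the size of
$B=P_+\oplus P_-\oplus X_0\oplus V$. The new pair $(Q,Q_2)$ is homotopy equivalent
to the wedge of the old one with $(\bigvee D^3,\bigvee S^2)$. On the added part,
use the cone on a map with matrix $B$. This does not change the homotopy class of
$f|Q$, and the two matrices become
\[
A_2\oplus B\cong P_+\oplus(E\oplus V),\qquad
A_3\oplus B\cong X_0\oplus(O\oplus V)\oplus P_- .
\]
Any change of basis in these two degrees is realized by handle slides
\cite[Theorem 7.6]{Mi}. So we may assume that the matrices on the $2$-handles and
on the $3$-handles are, respectively,
\begin{equation}\label{blocks}
P_+\oplus\begin{pmatrix}X_1&*\\0&X_2\end{pmatrix},\qquad
X_0\oplus\begin{pmatrix}X_1&*\\0&X_2\end{pmatrix}\oplus P_- .
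\end{equation}
We label each handle by its diagonal block.

{\it Step 3: the $2$-handles.}
Write the $0$-handle as the union of $M_0=S^3\times D^{m-3}$ and a $4$-handle,
which we label $X_0$. By general position, the $2$-handles can be attached
disjointly to $\partial M_0$, away from this $4$-handle. In each $2$-handle
$D^2\times D^{m-2}$ labelled $X_1$ or $X_2$, write $D^{m-2}$ as the union of
$S^1\times D^{m-3}$ and a $2$-handle. This splits the given handle into a round
$2$-handle and a $4$-handle, and both inherit its label. The base circle has the
cap $\{*\}\times D^2\subset\partial M_0$.

Let $M_1$ be $M_0$ with the handles labelled $P_+$. Let $M_2$ and $M_3$ be obtained
by adding in turn the round handles labelled $X_1$ and $X_2$. Then $Q_2$ is $M_3$
with disjoint $4$-handles attached.

For a block $X$, let $S(X)$ be the wedge of $2$-spheres indexed by its basis. The
attaching maps of the $2$-handles are null-homotopic in $M_0$. Hence $Q_2$ is
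homotopy equivalent to
\[
Y=D^4\vee S(P_+)\vee\bigl(D^2_+\wedge S(X_1)\bigr)\vee
\bigl(D^2_+\wedge S(X_2)\bigr),
\]
compatibly with all the subspaces formed by the handles above. Here $M_0$
corresponds to $S^3\subset D^4$, and the round handles correspond to
$S^1_+\wedge S(X_\nu)$.

Define $F:Y\to Y$ as follows. It is the identity on $D^4$, it has matrix $P_+$ on
$S(P_+)$, and it is $\id\wedge X_1$ on $D^2_+\wedge S(X_1)$. On the last summand,
first apply $\id\wedge\psi$, where $\psi:S(X_2)\to S(X_2)\vee S(X_1)$ realizes the
two blocks in the column of $X_2$ in the first matrix of \eqref{blocks}. Then send
$(z,x)\in D^2_+\wedge S(X_1)$ to $(z_0,x)$, for a fixed $z_0\in S^1$.

The map $F$ induces the first matrix of \eqref{blocks} on $H_2(Y)$. Since $Y$ has
the homotopy type of a wedge of $2$-spheres, we may deform $f|Q_2$ to the map
corresponding to $F$. Then $f|M_0$ is homotopic to the identity, and $(M_1,M_0)$ is
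of type (H). The pairs $(M_2,M_1)$ and $(M_3,M_2)$ are of type (R), because their
classes $c_i$ come from the inclusions of the summands $S^1_+\wedge S^2$, and $F$
acts on these by $X_\nu$ modulo the lower member. Finally, for each $\nu=0,1,2$,
the map $f$ preserves the union of $M_3$ and the $4$-handles labelled $X_\nu$, and
it acts on their cores by $X_\nu$. For $\nu=2$ this is where the point $z_0$ is
used.

{\it Step 4: the $3$-handles.}
The belt spheres of the $4$-handles have dimension $m-5$. By general position, the
$3$-handles can be attached to $\partial M_3$ away from the $4$-handles. Let $G$ be
$M_3$ with all the $3$-handles. The pair $(Q,G)$ is $3$-connected, so we can deform
$f$, relative to $Q_2$, until it preserves $G$. On
\[
\pi_3(G,M_3)\cong H_3(G,M_3)\cong H_3(Q,Q_2)
\]
it acts by the second matrix of \eqref{blocks}. After a further homotopy relative
to $Q_2$, each $3$-handle is therefore mapped into the union of $M_3$ and the
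$3$-handles of its own and earlier blocks.

For $\nu=0,1,2$, let $M_{4+\nu}$ be $M_{3+\nu}$ with the $3$- and $4$-handles
labelled $X_\nu$. These manifolds are preserved by $f$, and their boundaries are
connected since $4\le m-2$. In the pair $(M_{4+\nu},M_{3+\nu})$, the map $f$ acts
by the same matrix $X_\nu$ on the cores $a_i$ of the $3$-handles and on the cores
$b_i$ of the $4$-handles. By Lemma \ref{asimov} and the naturality of
\eqref{split}, this pair is of type (R), with $l=m-4\ge2$. The remaining pair
$(Q,M_6)$ is of type (H), with $k=3$ and matrix $P_-$.
\end{proof}

\section{Confined maps}
\subsection{The definition}
For a continuous map $g:N\to\Int N$, let $\CR(g)$ be the chain recurrent set. It is
compact, it contains the periodic points, and $g(\CR(g))=\CR(g)$. If a compact set
$K$ satisfies $g(K)\subset\Int K$, then $\CR(g)\cap K=\CR(g|K)$, and
$\CR(g)\setminus K$ is compact and invariant. Any neighborhood of $\CR(g)$ contains
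the periodic points of all maps sufficiently $C^0$-close to $g$.
\begin{defn}\label{confined}
The map $g$ is {\it confined} if there is a closed smooth submanifold
$T\subset\Int N$, with components of possibly different dimensions, such that the
following hold.
\begin{enumerate}
\item The isolated points of $T$ are permuted by $g$. Every other component is
either a copy of $S^3$ on which $g$ is the Hopf rotation through $\alpha$, or a
product $S^1\times\Sigma$ on which $g(\theta,\sigma)=(\theta+\alpha,\gamma(\sigma))$
for a continuous map $\gamma$.
\item $\CR(g)\subset T$, and $g$ is smooth near $\CR(g)$.
\item Near $\CR(g)$ there are vector-valued functions $u$ and $v$, of locally
constant dimensions, such that $(u,v)$ is a submersion with zero set $T$ and
\[
u\circ g=\Lambda u,\qquad v\circ g=0 .
\]
Here $\Lambda$ is a locally constant square matrix with $|\Lambda w|\ge2|w|$ for
all $w$.
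\end{enumerate}
\end{defn}
The periodic points of a confined map are exactly the isolated points of $T$, and
they are hyperbolic.
\begin{ex}\label{hopf}
The map $(z,y)\mapsto(e^{2\pi\sqrt{-1}\alpha}z,0)$ of $S^3\times D^{m-3}$ is
confined, with $T=S^3\times0$ and $v=y$. It is homotopic to the identity and has
no periodic points.
\end{ex}

\subsection{Extension over an elementary pair}
\begin{prop}\label{extension}
Let $(N',N)$ be elementary for $f$, and suppose that $f|N$ is homotopic in $N$ to a
confined map $g$. Then $f$ is homotopic to a confined map of $N'$. In case
{\rm (R)} its periodic orbits are those of $g$. In case {\rm (H)} there is in
addition one orbit of type $(p,(-1)^k,\Delta)$ for each cycle of $P$ of length $p$
whose signs have product $\Delta$.
\end{prop}
\begin{proof}
Let $N_0$ be $N$ with a collar removed, and regard $g$ as a map of $N_0$. We write
$I^k$ for the disc $D^k$ in a handle.

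{\it Case} (H). Extend $g$ to $N$ by composing it with the retraction onto $N_0$,
and deform $f$ to agree with $g$ on $N$. Since $\pi_k(N',N)\cong H_k(N',N)$, the
class of $f$ on a core is either zero or $\pm$ the class of another core. In the
first case, deform $f$ relative to $N$ so that it maps the handle into $\Int N$. In
the second case, deform it so that
\[
(x,y)\longmapsto(\pm2x_1,2x_2,\dots,2x_k,0)
\]
on $\frac12I^k\times D^l$, with values in the other handle, and so that the rest of
the handle is mapped into $N\cap\Int N'$. The new chain recurrent points are the
centers of the handles in the cycles of $P$. Add them to $T$, with $u=x$ and $v=y$.

{\it Case} (R). We proceed in five steps.

{\it Step 1: an attracting circle.}
Choose an embedded circle $\lambda\subset\partial N_0$ with a cap. If $r=1$, take a
parallel copy of the base circle, with the corresponding cap. If $r>1$, take the
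boundary of a small disc, with this disc as its cap. Inside the collar, attach
\[
Z=S^1\times[0,3]\times D^{m-2}
\]
to $N_0$ along a tubular neighborhood $S^1\times0\times D^{m-2}$ of $\lambda$. Put
$N_1=N_0\cup Z$. Then $N$ is $N_1$ with a collar added. Prolong the coordinate
$s\in[0,3]$ into $N_0$ down to $s=-\frac12$, and set
\[
g(\theta,s,y)=(\theta+\alpha,\min\{2s-1,2\},0)\qquad\text{for } s\ge\tfrac13 .
\]
Let $o(\theta)=(\theta,2,0)$. Let $\delta$ be the null-homotopy of $o$ which runs
down $Z$ and then follows the cap of $\lambda$.

Since $N_0$ is simply connected, $g$ extends over $0\le s\le\frac13$ with values in
$\Int N_0$. The extension can be altered by any element of $\pi_2(N_0)$, and
$\delta$ crosses this strip once. So we can choose it such that
\begin{equation}\label{cap}
g\circ\delta\simeq\delta(\,\cdot+\alpha)
\quad\text{as null-homotopies of } o(\,\cdot+\alpha).
\end{equation}
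The new chain recurrent points form the circles $s=1$ and $s=2$ in $y=0$. Add the
first circle to $T$, with $u=s-1$ and $v=y$. The second circle is $o$, and it will
lie in the component constructed in Step 3.

Let $\bar g:N\to\Int N_1$ be the composite of $g$ with the collar retraction, and
deform $f$ to agree with $\bar g$ on $N$. The annulus $S^1\times[2,3]\times0$ has a
neighborhood $W=S^1\times D^{m-1}$ in $\Int N$ on which
$\bar g(\theta,z)=o(\theta+\alpha)$.

{\it Step 2: based cores.}
Let $J$ be the union of all the faces of $I^k$ except $x_k=-1$. We call the
$x_1$-axis of $I^k$ simply the {\it axis}. Its endpoints $\pm e_1$ lie in $J$.
Transport the classes $c_i$ along $\delta$ to the base point $o$, and represent
them by maps $d_i:S^1\times I^k\to\Int N'$ such that
\begin{itemize}
\item $d_i(S^1\times\partial I^k)\subset N_1$, and $d_i(\theta,x)=o(\theta)$ for
$x\in J$;
\item $d_i(\theta,x)=(\theta,2x,0)$ in the $i$th handle for $x\in\frac12I^k$, and
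the rest is mapped into $N$.
\end{itemize}
The part outside $\frac12I^k$ is a homotopy
$\beta_i^t:S^1\times\partial I^k\to N$, $0\le t\le1$, from the boundary value of
$d_i$ to the attaching map of the core.

Each base circle is homotopic to the tip $S^1\times\{3\}\times0$ of $Z$ within the
collar of $N_1$, compatibly with the caps. For $r=1$ this holds by the choice of
$\lambda$. For $r>1$ it holds because the caps lie in the connected boundary. We
may therefore assume that each of the $2r$ annuli $\beta_i^t(\theta,\pm e_1)$ first
leaves $W$ as the product of $S^1$ with an arc, and then stays outside $N_1\cup W$.
By general position, the restrictions of the $d_i$ to $S^1\times\text{axis}$ fit
together to an embedding of $S^1\times\Gamma$. Here $\Gamma$ is a bouquet of $r$
circles, whose vertex corresponds to $o$, and the embedding is smooth away from the
vertex.

{\it Step 3: the invariant submanifold.}
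If $r=1$, put $\Sigma=\Gamma$, which we take to be smooth at the vertex. If $r>1$,
we enlarge $S^1\times\Gamma$ to a closed submanifold $S^1\times\Sigma$, with
$\Sigma$ a surface. Fix a small smooth circle $C\subset D^2$ which passes through
$0$ and is straight near $0$.
\begin{itemize}
\item In each handle take $S^1\times\text{axis}\times C$, where $D^2\subset D^l$.
This uses $l\ge2$.
\item In $W$ take $S^1\times\Sigma_0$. Here $\Sigma_0\subset D^{m-1}$ is a sphere
with $2r$ holes which contains the star $\Gamma\cap D^{m-1}$, and whose ends are
thin tubes of the form $\text{arc}\times C$.
\item Along each remaining annulus, a normal $2$-frame is now given on both
boundary circles. It extends over the annulus, because the Stiefel manifold
$V_2(\R^{m-2})$ is simply connected for $m\ge6$. Use it to embed
$\text{annulus}\times D^2$, and take $\text{annulus}\times C$.
\end{itemize}
Add $S^1\times\Sigma$ to $T$. It meets $N_1$ only inside $W$, so it is disjoint
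from the earlier components.

{\it Step 4: the map on $N$.}
We deform $\bar g$ by a homotopy $H_\tau:N\to\Int N_1$, $0\le\tau\le1$, which is
stationary on $N_1\cup W$. On the annuli and on the boundaries of the cores, put
\begin{equation}\label{homotopy}
H_\tau\bigl(\beta_i^t(\theta,x)\bigr)=
\bar g\bigl(\beta_i^{(1-\tau)t}(\theta,x)\bigr)
\qquad\text{if } x=\pm e_1 \text{ or } t=1 .
\end{equation}
This is stationary on the initial parts of the annuli in $W$. Extend it over the
thickened annuli and the attaching regions so that $H_1$ is constant on their
fibers $D^2$ and $D^l$. Then extend it over $N$ by the homotopy extension property.
Set $g=H_1$ on $N$. In particular,
\begin{equation}\label{gap}
g(\theta,\sigma)=o(\theta+\alpha)\qquad\text{on } (S^1\times\Sigma)\cap N .
\end{equation}

{\it Step 5: the map on the handles.}
By (R) and \eqref{cap}, the class of $f\circ d_i$ is a word in the classes of the
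maps $d_j(\,\cdot+\alpha,\cdot\,)$. Multiplication is concatenation in $x_1$, and
inversion is reflection in $x_1$. Hence $f\circ d_i$ is homotopic, relative to
$S^1\times\partial I^k$, to a map $h_i$ of the following form. On
$x_k\ge-\frac34$ it is the concatenation given by the word, with $x_k$
reparametrized only outside $[-\frac12,1]$. On $x_k\le-\frac34$ it takes values in
$N_1$. On the $i$th handle define
\[
g(\theta,x,y)=h_i(\theta,x).
\]
By \eqref{homotopy} with $t=1$, this agrees with $H_1$ on the attaching region. We
obtain a continuous map $g:N'\to\Int N'$ with $g(N)\subset\Int N_1$.

We check that $g$ is homotopic to $f$. Consider the square
$(\tau,t)\mapsto H_\tau\circ\beta_i^t$. Its side $t=0$ is constant, and by
\eqref{homotopy} its side $t=1$ retraces its side $\tau=0$. So the loop
$t\mapsto g\circ\beta_i^t$ is null-homotopic, and
$g\circ d_i\simeq h_i\simeq f\circ d_i$ relative to the boundary. The maps $f$ and
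$g$ agree on $N_1$. Moreover $N'$ is homotopy equivalent, relative to $N_1$, to
$N_1$ with the $d_i$ attached. Thus $g\simeq f$.

It remains to check Definition \ref{confined}. Concatenation in $x_1$ respects the
axes, so $h_i$ maps $S^1\times\text{axis}$ into $S^1\times\Gamma$ and adds $\alpha$
to $\theta$. Together with \eqref{gap}, this proves (1).

Write $x=(x_1,x')$. Outside finitely many boxes $S^1\times B\times D^l$, one for
each letter of each word, the handles are mapped into $N$. On each box,
\[
g(\theta,x_1,x',y)=(\theta+\alpha,\ell_B(x_1),2x',0)
\]
for an affine function $\ell_B$. The compact invariant set $\CR(g)\setminus N$ lies
in the boxes, away from $\partial B$. Its points have $y=0$ because they are
images, and $x'=0$ because $x'$ is doubled at each step. So they lie in $T$. Near
them, take $u=x'$, and let $v$ consist of the coordinates of $y$ normal to $C$, or
of all of $y$ if $r=1$. Near $o$, there is no $u$, and we let $v$ be normal
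coordinates of $T$. Then (2) and (3) hold, and no isolated points have been added
to $T$.
\end{proof}

\begin{rem}
The surface $\Sigma$ is needed because we shall make the invariant set analytic.
The graph $\Gamma$ carries the horseshoes but is not a manifold. A surface which
surrounds it in the contracting directions is a closed manifold, and it carries
the same recurrence.
\end{rem}

\section{The realization theorem}
\begin{thm}\label{main}
Let $M$ be a closed, simply connected, real-analytic manifold of dimension at
least six, and let $f:M\to M$ be continuous. For a finite, possibly empty, list of
triples $(p_i,\epsilon_i,\Delta_i)$ with $p_i\ge1$ and $\epsilon_i,\Delta_i=\pm1$,
the following conditions are equivalent.
\begin{enumerate}
\item $\zeta_f(t)=\prod_i(1-\Delta_it^{p_i})^{-\epsilon_i}$.
\item $f$ is homotopic to a real-analytic map whose periodic points form exactly
one hyperbolic orbit of type $(p_i,\epsilon_i,\Delta_i)$ for each $i$.
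\end{enumerate}
\end{thm}
\begin{proof}
That (2) implies (1) is \eqref{zeta}. Assume (1), and take the filtration of
Proposition \ref{filtration}. Start from Example \ref{hopf} on $M_0$, and apply
Proposition \ref{extension} to each pair in turn. We obtain a confined map of $M$
which is homotopic to $f$. Its periodic orbits come from the cycles of $P_+$, with
$k=2$, and from the cycles of $P_-$, with $k=3$. So they have the prescribed types.
Proposition \ref{analytic} completes the proof.
\end{proof}
\begin{cor}\label{converse}
For $M$ and $f$ as above, the following conditions are equivalent.
\begin{enumerate}
\item The sequence $L(f^n)$ is bounded.
\item $f$ is homotopic to a $C^1$ map with finitely many periodic points.
\item $f$ is homotopic to a real-analytic map with finitely many periodic points.
\end{enumerate}
In {\rm (3)} one can have exactly $|a_p|$ orbits of least period $p$ for every $p$,
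all hyperbolic, where the $a_p$ are the integers of Lemma $\ref{bounded}$.
\end{cor}
\begin{proof}
Clearly (3) implies (2), and (2) implies (1) by Theorem \ref{shub}. Under (1),
apply Theorem \ref{main} to the list which contains $|a_p|$ copies of
$(p,\operatorname{sign}a_p,1)$ for each $p$.
\end{proof}
\begin{cor}\label{free}
For $M$ and $f$ as above, $f$ is homotopic to a real-analytic map without periodic
points if and only if $L(f^n)=0$ for all $n\ge1$.
\end{cor}
\begin{proof}
This is Theorem \ref{main} for the empty list.
\end{proof}
\begin{ex}
Let $M=(S^3\times S^4)\#(S^3\times S^4)$, the boundary of an $8$-ball with two
$3$-handles. Handle slides give an orientation preserving diffeomorphism $f$ which
acts by $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on $H_3$ and
by ${}^tA^{-1}$ on $H_4$. Then
\[
L(f^n)=1-\tr A^n+\tr A^{-n}-1=0 .
\]
By Yomdin's theorem \cite{Y}, every $C^\infty$ map homotopic to $f$ has entropy at
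least $\log\frac{3+\sqrt5}{2}$. By Corollary \ref{free}, one of these maps is
analytic and has no periodic points.
\end{ex}

\appendix
\section{Analytic approximation of confined maps}
The first lemma is standard.
\begin{lem}\label{relative}
Let $T\subset M$ be a closed analytic submanifold, and let $g:M\to M$ be a smooth
map whose restriction to $T$ is analytic. Then $g$ is a $C^1$-limit of analytic
maps which agree with $g$ on $T$.
\end{lem}
\begin{proof}
Embed $M$ analytically in $\R^d$ \cite{Gr}. By Cartan's Theorems A and B \cite{C},
$g|T$ extends to an analytic map $G:M\to\R^d$, and the ideal sheaf of $T$ is
generated by finitely many global analytic functions $w_j$. Since $g-G$ vanishes on
$T$, a partition of unity gives $g-G=\sum_jw_j\varphi_j$ with $\varphi_j$ smooth.
Approximate the $\varphi_j$ by polynomial maps, and compose with the analytic
retraction of a tubular neighborhood onto $M$.
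\end{proof}
\begin{prop}\label{analytic}
A confined map $g:M\to M$ is homotopic to an analytic map whose periodic orbits are
all hyperbolic and correspond bijectively to those of $g$, with the same types.
\end{prop}
\begin{proof}
Give each $\Sigma$ an analytic structure, and approximate the embeddings of the
components of $T$ by analytic ones. After conjugating $g$ by a diffeomorphism
isotopic to the identity, we may assume that these embeddings are analytic. Fix a
compact neighborhood $U$ of $\CR(g)$ near which $g$ is smooth and Definition
\ref{confined}(3) holds.

Approximate $g$ uniformly by a smooth map which equals $g$ on $U$ and still has the
form of Definition \ref{confined}(1) on $T$. By a $C^1$-small change, make each map
$\gamma$ analytic. Then apply Lemma \ref{relative}. We obtain analytic maps $g'$,
arbitrarily $C^0$-close to $g$ on $M$ and $C^1$-close to $g$ on $U$, which have the
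form (1) on $T$ and agree with $g$ on its isolated points. In particular
$g'\simeq g$.

Fix a sufficiently small neighborhood $U'\subset U$ of $\CR(g)$. For $g'$ close
enough to $g$, all periodic orbits of $g'$ lie in $U'$. Because $g'(T)\subset T$,
the functions $u\circ g'-\Lambda u$ and $v\circ g'$ vanish on $T$ near $\CR(g)$.
Their derivatives are as small as we wish. By the mean value theorem, we may assume
that on $U'$
\[
|u\circ g'|\ge2|u|-\tfrac14(|u|+|v|),\qquad
|v\circ g'|\le\tfrac14(|u|+|v|).
\]
Let $a$ and $b$ be the maxima of $|u|$ and $|v|$ on a periodic orbit of $g'$. Then
$a\ge2a-\frac14(a+b)$ and $b\le\frac14(a+b)$. Hence $a+b\le\frac12(a+b)$, so
$a=b=0$ and the orbit lies in $T$.

Since $\alpha$ is irrational, the components of $T$ of positive dimension contain
no periodic points of $g'$. The remaining orbits are those of $g$. They stay
hyperbolic, with the same types, because $g'$ is $C^1$-close to $g$ along them.
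\end{proof}

\end{document}
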